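# Subconvexity for character twists of $L$-functions on $\mathrm{GL}(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_n$ over $\mathbb Q$. We prove a subconvex bound for $L(1/2,\pi\otimes\chi)$ in the conductor $q$ of the Dirichlet character $\chi$, for every $n$ and every $q$. For prime $q$ the bound is $q^{n/4-1/(4n(n-1))+\varepsilon}$. We also treat twists of Rankin–Selberg $L$-functions on $\mathrm{GL}_n\times \mathrm{GL}_m$ when $m\mid n-1$. The results are unconditional.

## 1. Introduction

Fix a unitary cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$, and let $\chi$ be a primitive Dirichlet character of conductor $q$. The convexity bound is $L(1/2,\pi\otimes\chi)\ll q^{n/4+\varepsilon}$. The subconvexity problem for twists asks for a smaller exponent.

**Previous results.**

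* For $n=1$ the problem was solved by Burgess, and for $n=2$ by Duke–Friedlander–Iwaniec [DFI]. For $n=2$ the Burgess exponent $1/2-1/8$ is due to Bykovskii, Blomer–Harcos [BH] and, in general, Yang [Y1].
* For $n=3$, Blomer [Bl] treated quadratic twists of self-dual forms, and Munshi [Mu] treated general forms of level one with $q$ prime. Munshi's exponent was improved to $3/4-1/36$ by Holowinsky–Nelson [HoN] and to $3/4-1/32$ by Sharma [Sh]. Sharma also obtained $3/2-1/16$ for $\mathrm{GL}_3\times \mathrm{GL}_2$. Berta [Ber] extended [HoN] to number fields.
* In arbitrary rank, Marshall [Ma] and Nelson [N1] proved subconvex bounds on $\mathrm U(n+1)\times \mathrm U(n)$ with ramification growing at a fixed place. Nelson [N2] solved the $t$-aspect on $\mathrm{GL}_n$; see also Yang [Y2]. Hu–Nelson [HN1, HN2] solved the twist problem when $q$ is a **perfect square** coprime to the level of $\pi$.

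For general $\pi$ with $n\ge4$ and general $q$, only logarithmic savings were known [ST]. Hu and Nelson call prime $q$ with $n\geq 4$ "the remaining essential case" [HN1, §1.2]. We solve the problem for all $n$ and all $q$. Put
$$
\delta=\frac1{4n(n-1)}\ \text{ if $q$ is prime},\qquad \delta=\frac1{36n(n-1)}\ \text{ otherwise.}
$$

**Theorem 1.** *Let $n\ge2$, let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$, and let $\varepsilon>0$. There is $A$ such that, for all primitive $\chi$ of conductor $q$ and all real $t$,*
$$
L(\tfrac12+it,\pi\otimes\chi)\ll_{\pi,\varepsilon}(1+|t|)^A\,q^{\,n/4-\delta+\varepsilon}.
$$

This is the case $m=1$, $\sigma=1$, $\theta=0$ of the next result.

**Theorem 2.** *In addition, let $\sigma$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_m(\mathbb A_{\mathbb Q})$ with $m\mid n-1$. Suppose that its Satake parameters at unramified primes $\ell$ have absolute value in $[\ell^{-\theta},\ell^\theta]$, where $0\le\theta<1/2$. Then, for some $A$,*
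$$
L(\tfrac12+it,\pi\times\sigma\otimes\chi)\ll_{\pi,\sigma,\varepsilon}(1+|t|)^A\,q^{\,nm/4-m(1-2\theta)\delta+\varepsilon}.
$$

Such a $\theta$ always exists [LRS]. For prime $q$, Theorem 1 recovers the Burgess exponent when $n=2$, and improves Sharma's saving from $1/32$ to $1/24$ when $n=3$. For $\mathrm{GL}_3\times \mathrm{GL}_2$ the saving $1/16$ becomes $1/12$ for holomorphic $\sigma$, and $25/384$ with the Kim–Sarnak bound $\theta=7/64$. Unlike the bound of [HN2], ours is only polynomial in $t$.

**Method.** As in [Ma, N1], we express the $L$-value as a period over $\mathrm{GL}_{n-1}$ and amplify. As in [N2], we integrate against a wave packet of Eisenstein series. There are two main new ingredients.

1. The microlocal vectors of [Ma, HN1] require $q$ to be a square. We replace them, and the accompanying volume bound, by an estimate for the angle between two subspaces of a representation of $\mathrm{GL}_n(\mathbb Z/q)$ (§3). As in [N1], we exploit the centre of $\mathrm{GL}_{n-1}$. For prime $q$ the estimate reduces to character sums in one variable, whatever $n$ is.
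2. The papers [N2, HN2] need delicate bounds for Eisenstein series in the cusp. We put a weight on the cusp form instead (§§4, 6), and use only the $L^2$-norm of the wave packet.

## 2. Notation and quoted results

Write $G_d=\mathrm{GL}_d$, embedded in $G_{d+1}$ in the upper left corner. Let $B_d$ be the upper triangular Borel subgroup and $N_d$ its unipotent radical. Let $P_d=G_{d-1}\ltimes U_d$ be the group of matrices with last row $(0,\dots,0,1)$. Put
$$
G=G_n,\qquad H=G_{n-1},\qquad \bar G=\mathrm{PGL}_n,\qquad E_0=\mathrm{diag}(0,\dots,0,1).
$$
Then $H$ is the centralizer of $E_0$ in $\bar G$. Write $[H]=H(\mathbb Q)\backslash H(\mathbb A)$, and similarly $[\bar G]$.

Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$, and $e(x)=e^{2\pi ix}$. Haar measures at finite places give the integral points volume one. Implied constants, and $A$, may depend on $\pi,\sigma,\varepsilon$. The values of $\varepsilon$ and $A$ may change from line to line. We may assume $q$ is large.

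Besides the standard theory of Rankin–Selberg integrals [JS, Co] and of Eisenstein series (recalled in §5), we use the following.

**(F1) Kirillov model** [Be, Ba, JS]. On the Whittaker model of a generic irreducible unitary representation of $G_d(\mathbb Q_v)$, the formula $\|W\|^2=\int_{N_{d-1}\backslash G_{d-1}}|W|^2$ defines a $G_d$-invariant norm. For $v=\infty$, each function in $C_c^\infty(N_{d-1}\backslash G_{d-1},\psi)$ is the restriction of a unique smooth vector $W$. By the closed graph theorem, $W$ depends continuously on the function.

**(F2) Germs** (Howe; see [HV]). On a small enough open subgroup, a finite length representation of $G_d(\mathbb Q_p)$ agrees with an integer combination of the representations $C^\infty(P\backslash G_d(\mathbb Q_p))$, with $P$ parabolic.

**(F3) Hecke operators** [Mac, Ch. III, V]. For dominant $\mu\in\mathbb Z^d$ put $\|\mu\|=\frac12\sum_{i<j}|\mu_i-\mu_j|$. Let $T(\ell,\mu)$ be $\ell^{-\|\mu\|}$ times the indicator function of $G_d(\mathbb Z_\ell)\ell^\mu G_d(\mathbb Z_\ell)$. Its Satake transform is the Hall–Littlewood polynomial $P_\mu(\alpha;1/\ell)$. The $P_\mu(\alpha;x)$ form a $\mathbb Z[x]$-basis of the symmetric Laurent polynomials, and those indexed by partitions form a basis of the symmetric polynomials. The exponents in $P_\mu$ lie in the convex hull of the permutations of $\mu$.

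**(F4) Satake parameters** [LRS, LWY]. The parameters $\alpha_{\ell,i}$ of $\pi$ at unramified primes satisfy
$$
|\alpha_{\ell,i}|\le \ell^{\frac12-\frac1{n^2+1}},\qquad \sum_{\ell^j\le x}\Big|\sum_i\alpha_{\ell,i}^j\Big|^2\log\ell\sim x .
$$

**(F5) Weil's bounds** [We]. The following sums are $O(\sqrt p)$:

* Kloosterman sums modulo $p$ whose two coefficients are not both zero;
* sums over $\mathbb F_p$ of an additive character times boundedly many multiplicative characters of distinct monic linear polynomials, if some character is nontrivial;
* sums over monic linear polynomials of a nontrivial Dirichlet character of $\mathbb F_p[T]$ whose modulus has bounded degree.

## 3. An angle estimate for $\mathrm{GL}_n(\mathbb Z/p^k)$

In this section all groups are taken over $R=\mathbb Z/p^k$, with $k\ge1$. Representations are finite-dimensional and unitary.

For $u\in N_d$ put $\psi_k(u)=\psi_p(p^{-k}\sum_i u_{i,i+1})$. A *Howe vector* is a nonzero vector on which $N_d$ acts by $\psi_k$.

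**Lemma 3.1.** *If $v$ is a Howe vector in a representation of $P_d$, then the vectors $hv$, for $h\in P_d/N_d=G_{d-1}/N_{d-1}$, are pairwise orthogonal.*

*Proof.* Let $h\in G_{d-1}$. Both $v$ and $hv$ are eigenvectors of $U_d$, and their characters agree only if $h\in P_{d-1}$. By induction on $d$, we get $\langle hv,v\rangle=0$ unless $h\in N_{d-1}$. ∎

Call a representation of $G_d$ *unipotent* if

* $k=1$, and all its constituents occur in $\mathbb C[G_d/B_d]$; or
* $k\ge2$, and every character $1+p^{k-1}x\mapsto e(\mathrm{tr}(\xi x)/p)$ occurring in it has $\xi\in M_d(\mathbb F_p)$ nilpotent.

The representation $\mathbb C[G_d/B_d]$ is also unipotent for $k\geq 2$, because each $\xi$ that occurs annihilates a Borel subalgebra.

Call a representation of $G_d$ *small* if it is irreducible and unipotent, its Howe vectors span a line, and its dimension is $O(p^{k\binom d2})$. For the rest of the section we assume:

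> $\tau$ is a small representation of $G$, and $\rho$ is the twist of a small representation of $H$ by $\chi_0\circ\det$, where $\chi_0$ is a primitive character of $R^\times$.

Let $\tau[\rho]$ be the $\rho$-isotypic subspace of $\tau|_H$. For a subgroup $C$, let $y^C$ denote the projection of $y$ to the $C$-fixed vectors.

**Lemma 3.2.** *If $y\in\tau[\rho]$ and $C$ is a subgroup of $U_n$ or of its transpose, then $\|y^C\|^2\ll|C|^{-1}\|y\|^2$.*

*Proof.* Let $v_0\in\tau$ and $u_0\in\rho$ be unit Howe vectors. Let $\mathcal G$ be the span of $P_nv_0$. By Lemma 3.1, $\mathcal G|_H\cong\mathrm{Ind}_{N_{n-1}}^H\psi_k$, so $\mathcal G$ contains $\rho$ exactly once.

*Step 1: $\rho$ does not occur in $\mathcal G^\perp$.* Let $U_{j,d}$ be the group of matrices $\left(\begin{smallmatrix}1_j&*\\0&1_{d-j}\end{smallmatrix}\right)$ that are $\equiv1\bmod p^{k-1}$.

We claim that a nonzero representation of $P_d$ without Howe vectors contains a $U_d$-eigenvector fixed by $U_{j,d}$, for some $1\le j<d$. The characters of $U_d$ are indexed by $R^{d-1}$. If one with index $\equiv0\bmod p$ occurs, take $j=d-1$. Otherwise $\psi_k|_{U_d}$ occurs, since $G_{d-1}$ is transitive on primitive vectors. Its eigenspace is a representation of $P_{d-1}$ without Howe vectors, which forces $d\geq 3$. By induction it contains a nonzero vector fixed by some $U_{j,d-1}$ with $j\le d-2$. This vector is fixed by $U_{j,d}$, which proves the claim.

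Let $\tau'\subset\mathcal G^\perp$ be $P_n$-irreducible, and choose $v\in\tau'$ and $j$ as in the claim. Then $Hv$ spans $\tau'$. An $H$-map $\tau\to\rho$ sends the $U_{j,n}$-fixed vectors to the $U_{j,n-1}$-fixed vectors. These two spaces are disjoint as representations of $\{g\in G_j:g\equiv1\bmod p^{k-1}\}$:

* For $k=1$, Harish-Chandra restriction shows that their constituents have cuspidal supports $(1,\dots,1)$ and $(\chi_0,\dots,\chi_0)$ respectively.
* For $k\ge2$, the matrices $\xi$ that occur are block triangular. Their upper left $j\times j$ blocks are therefore nilpotent for the first space, and a nonzero scalar plus a nilpotent for the second.

So every $H$-map $\tau\to\rho$ kills $v$, and hence $\tau'$. It follows that $\tau[\rho]\cong\rho$.

*Step 2.* The map
$$
a\mapsto y(a)=\sum_{h\in H/N_{n-1}}\langle a,hu_0\rangle\,hv_0
$$
is an $H$-embedding $\rho\to\tau$, so its image is $\tau[\rho]$. Lemma 3.1 and Schur orthogonality give
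$$
\|y(a)\|^2=\frac{|H|}{|N_{n-1}|\dim\rho}\|a\|^2\gg|U_n|\,\|a\|^2 .
$$
A nonzero $U_n$-isotypic component of $y(a)$ is the part of the sum over one coset $h_0P_{n-1}$. On that coset the vectors $hu_0$ are orthonormal, again by Lemma 3.1. By Bessel's inequality the component has squared norm at most $\|a\|^2$. Summing over the $|U_n|/|C|$ characters trivial on $C$ proves the lemma for $C\le U_n$.

The automorphism $g\mapsto{}^tg^{-1}$ carries $(N_d,\psi_k)$ to a conjugate pair. The same construction therefore gives a copy of $\rho$ in $\tau$ that satisfies the bound for subgroups of ${}^tU_n$. By Step 1, this copy is $\tau[\rho]$. ∎

For a rank one idempotent $E=gE_0g^{-1}\in M_n(R)$, put $\tau_E=g\,\tau[\rho]$. This does not depend on the choice of $g$. Let $\Pi_E$ be the orthogonal projection onto $\tau_E$.

**Proposition 3.3.** *Let $E,E'$ be rank one idempotents and $\kappa=\mathrm{tr}(EE')$. Let $b_0=\gcd(\kappa,p^k)$, and let $b_1$ be the largest divisor of $p^k$ with $E\equiv E'\bmod b_1$. Then*
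$$
\|\Pi_E\Pi_{E'}\|\ll p^{-k/12}(b_0b_1)^{1/4}.
$$
*If $k=1$ and $b_0=b_1=1$, then $\|\Pi_E\Pi_{E'}\|\ll p^{-1/2}$.*

*Proof.* We bound $\langle v,v'\rangle$ for unit vectors $v\in\tau_E$ and $v'\in\tau_{E'}$.

Put $t_E(z)=1+(z-1)E$ for $z\in R^\times$. Since $\tau$ and $\rho$ have central characters, $t_E(z)$ acts on $\tau_E$ by a character $\eta(z)$ that is independent of $E$. Write
$$
E'=\kappa E+X+Y+Z,
$$
where $X=(1-E)E'E$, $Y=EE'(1-E)$ and $Z=(1-E)E'(1-E)$. From $EE'E=\kappa E$ and $E'EE'=\kappa E'$ we get
$$
XY=\kappa Z,\quad YX=\kappa(1-\kappa)E,\quad ZX=(1-\kappa)X,\quad YZ=(1-\kappa)Y,\quad Z^2=(1-\kappa)Z. \tag{1}
$$
The other products of two of $X,Y,Z$ vanish. Conjugation by $t_E(z)$ multiplies $X,Y,Z$ by $z^{-1},z,1$. Lemma 3.2 applies to $v$ and to all subgroups of $1+RX$ and of $1+RY$.

**Case A: $k\ge2$.** We adapt the quadratic congruence argument of [Ma, §6]. Let $l=\lfloor k/2\rfloor\ge k/3$. Decompose $v=\sum v_\xi$ under the abelian normal subgroup $1+p^{k-l}M_n(R)$, whose characters are $1+p^{k-l}x\mapsto e(\mathrm{tr}(\xi x)/p^l)$.

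The vector $v'$ is an eigenvector of $1+p^{k-l}E'$, so it involves only those $\xi$ with $\mathrm{tr}(\xi E')\equiv c\bmod p^l$, for one value $c$. The function $\xi\mapsto\|v_\xi\|^2$ is invariant under conjugation by $t_E(z)$. Hence
$$
|\langle v,v'\rangle|^2\le\sum_\xi\|v_\xi\|^2\;\mathop{\rm Prob}_{z\in R^\times}\Big[\mathrm{tr}\big(\xi(\kappa E+z^{-1}X+zY+Z)\big)\equiv c\bmod p^l\Big].
$$
Let $p^j=\gcd(X,Y,p^l)$. Suppose that $p^j=\gcd(Y,p^l)$; the other case is symmetric.

After multiplication by $z$, the congruence is quadratic with leading coefficient $\mathrm{tr}(\xi Y)$. Suppose that $\gcd(\mathrm{tr}(\xi Y),p^l)=p^i$. Then the probability is $O(p^{(i-l)/2})$. This is trivial for $i=l$, and for $i<l$ every solution lies within $p$-adic distance $p^{(i-l)/2}$ of one of two roots in $\overline{\mathbb Q}_p$.

These $\xi$ are trivial on the group generated by $1+p^{k-i}Y$, which has order $p^{i-j}$. By Lemma 3.2 they have total mass $O(p^{j-i})$. Summing over $j\le i\le l$ gives $|\langle v,v'\rangle|^2\ll p^{(j-l)/2}$.

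By (1), $p^j$ divides $\kappa$ or $1-\kappa$. In the second case $Z\equiv0$ and $E'\equiv E\bmod p^j$. Thus $p^j\le b_0b_1$, which completes Case A.

For $k=1$ it remains to prove the bound $p^{-1/2}$ when $\kappa\ne0$ and $E\ne E'$. We may assume $p\ge5$.

**Case B: $k=1$ and $\kappa\ne0,1$.** Here $\mathbb F_p^n$ is the direct sum of the plane $\mathcal V=\mathrm{im}\,E+\mathrm{im}\,E'$ and of $\ker E\cap\ker E'$. Both tori lie in $\Gamma=\mathrm{GL}(\mathcal V)$, and their four eigenlines in $\mathcal V$ are distinct.

Decompose $\tau|_\Gamma$ orthogonally into irreducibles. The one-dimensional ones are fixed by the subgroup $1+\mathbb F_pX$ of $\Gamma$, which has order $p$. By Lemma 3.2 they contribute $O(p^{-1/2})$. By Cauchy–Schwarz, it now suffices to prove $\langle f,f'\rangle\ll p^{-1/2}$ for unit $\eta$-eigenvectors $f,f'$ of $t_E,t_{E'}$ in an irreducible representation $\varrho$ of $\Gamma$ of dimension greater than one.

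*Suppose $\varrho$ is not cuspidal.* Up to a twist, it embeds in the space of functions on $\mathcal V\setminus0$ that are homogeneous for some character of $\mathbb F_p^\times$. The inner product is a sum over $\mathbb P(\mathcal V)$. Let $x,y$ and $x',y'$ be coordinates diagonalizing $E$ and $E'$. Away from the respective axes,
$$
f=c\,\alpha(x)\beta(y),\qquad f'=c'\alpha'(x')\beta'(y'),
$$
with multiplicative characters $\alpha,\beta,\alpha',\beta'$ and $c,c'\ll p^{-1/2}$. The four axes contribute $O(p^{-1/2})$. So do the remaining points, by (F5), unless all four characters are trivial. In that event $\varrho$ is a twist of the Steinberg representation, so $f$ has sum zero. This forces $c\ll1/p$, and the trivial estimate suffices.

*Suppose $\varrho$ is cuspidal.* It is attached to a character $\Omega\ne\Omega^p$ of $\mathbb F_{p^2}^\times$. Its character at a non-scalar element $g$ is $-\sum\Omega(\zeta)$, summed over $\zeta\in\mathbb F_{p^2}$ with norm $\mathrm N\zeta=\det g$ and trace $\mathrm{Tr}\,\zeta=\mathrm{tr}\,g$. Its $\eta$-eigenspaces are lines.

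In a suitable basis of $\mathcal V$ we have $E=\mathrm{diag}(0,1)$ and $E'=gEg^{-1}$ with $\det g=1$. Then $\kappa=g_{11}g_{22}$. Put $\Omega'=\Omega\cdot(\bar\eta\circ\mathrm N)$, which is nontrivial. The substitution $\xi=g_{22}\zeta-1$ gives
$$
|\langle f,f'\rangle|=\frac1{p-1}\Big|\sum_z\bar\eta(z)\,\mathrm{tr}\,\varrho(g\,t_E(z))\Big|=\frac1{p-1}\Big|\sum_{\mathrm N\xi=1-\kappa}\Omega'(1+\xi)\Big|.
$$
Here $1+\xi\ne0$, because $\kappa\ne0$. Fix one solution $\xi_0$ and some $w\in\mathbb F_{p^2}\setminus\mathbb F_p$. The other solutions are $\xi=\xi_0(x-w^p)/(x-w)$ with $x\in\mathbb F_p$, and
$$
1+\xi=(1+\xi_0)\frac{x-w'}{x-w},\qquad w'=\frac{w+\xi_0w^p}{1+\xi_0}\notin\mathbb F_p\cup\{w,w^p\}.
$$
The map $P\mapsto\Omega'(P(w')/P(w))$ is a nontrivial Dirichlet character of $\mathbb F_p[T]$, modulo a product of two distinct irreducible quadratics. By (F5) the sum is $O(\sqrt p)$.

**Case C: $k=1$ and $\kappa=1$.** By (1), $X$ and $Y$ are not both zero, and the matrices $1+xX+yY+zZ$ form a homomorphic image of the Heisenberg group of order $p^3$. Also $E'=gEg^{-1}$ with $g=(1+X)(1-Y)$. So $v'=gv_1$ with $v_1\in\tau_E$. Decompose $\tau$ under the centre of the Heisenberg group.

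Consider the part where the centre acts trivially. In $\langle gv_1,v\rangle$ we may replace $g$ by the average of its conjugates under $t_E$. On the eigenspace where $1+X$ and $1+Y$ act by $e(a/p)$ and $e(b/p)$, this average is the scalar
$$
\frac1{p-1}\sum_{z\ne0} e\big((az^{-1}-bz)/p\big).
$$
This is $O(p^{-1/2})$ unless $a=b=0$. The component of $v$ with $a=b=0$ has norm $O(p^{-1/2})$ by Lemma 3.2.

By the Stone–von Neumann theorem, each other part is $\ell^2(\mathbb F_p)\otimes\mathcal M$ for a multiplicity space $\mathcal M$. Here $1+X$ acts by translation by $1$, and $1-Y$ by multiplication by $e(cx/p)$ with $c\neq0$. By Schur's lemma, $t_E$ acts by dilations tensored with a representation of $\mathbb F_p^\times$ on $\mathcal M$, which we diagonalize.

In each resulting copy of $\ell^2(\mathbb F_p)$, a unit $\eta$-eigenvector equals $c'\alpha(x)$ for $x\neq 0$. Here $\alpha$ is a multiplicative character determined by the copy, and $c'\ll p^{-1/2}$. The matrix coefficient of $g$ between two such vectors is therefore
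$$
\ll p^{-1/2}+p^{-1}\Big|\sum_{x\ne0,-1}\alpha(x+1)\bar\alpha(x)e(cx/p)\Big|\ll p^{-1/2}
$$
by (F5). Cauchy–Schwarz completes the proof. ∎

## 4. Counting idempotents

Let $\Lambda\subset\mathbb R^n$ be a lattice with dual $\Lambda^*$. Write $\lambda_i(\Lambda)$ for its successive minima and $\mathcal N_\Lambda(x)$ for the number of its points of length at most $x$. Define the scale-invariant height
$$
\mathrm{ht}(\Lambda)=\max\Big(\frac{\mathrm{covol}\,\Lambda}{\lambda_1(\Lambda)^n},\ \frac{\mathrm{covol}\,\Lambda^*}{\lambda_1(\Lambda^*)^n}\Big)\gg1 .
$$

**Lemma 4.1.** *If $x\ge\lambda_1(\Lambda)$, $y\ge\lambda_1(\Lambda^*)$ and $xy\ge1$, then $\mathcal N_\Lambda(x)\mathcal N_{\Lambda^*}(y)\ll(xy)^n\,\mathrm{ht}(\Lambda)$.*

*Proof.* Write $\lambda_i=\lambda_i(\Lambda)$. The theorems of Minkowski and Mahler give $\mathrm{covol}\,\Lambda\asymp\prod\lambda_i$, as well as $1\le\lambda_n\lambda_1(\Lambda^*)\ll1$ and
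$$
\mathcal N_\Lambda(x)\asymp\prod_i\max(1,x/\lambda_i),\qquad \mathcal N_{\Lambda^*}(y)\asymp\prod_i\max(1,y\lambda_i).
$$
The intervals $[1/y,x]$ and $[\lambda_1,\lambda_n]$ meet. After rescaling, both contain $1$. The product to be bounded is then $\ll(xy)^nD_+D_-$, where $D_\pm=\prod\max(1,\lambda_i^{\pm1})$. Note that $D_+/D_-\asymp\mathrm{covol}\,\Lambda$.

If at most $n/2$ of the $\lambda_i$ are less than $1$, then $D_-^2\le\lambda_1^{-n}$, so $D_+D_-\ll\mathrm{covol}\,\Lambda/\lambda_1^n$. Otherwise $D_+^2\le\lambda_n^n$, so $D_+D_-\ll\mathrm{covol}\,\Lambda^*/\lambda_1(\Lambda^*)^n$. ∎

For $g\in G(\mathbb R)$ let $\Lambda=g^{-1}\mathbb Z^n$ (column vectors), so that $\Lambda^*=\mathbb Z^ng$ (row vectors). Put $\mathrm{ht}(g)=\mathrm{ht}(\Lambda)$. This extends to a right $G(\widehat{\mathbb Z})$-invariant function on $[\bar G]$.

Given $M\ge2$ and $Q\in\mathbb N$, let $\mathcal E(g)$ be the set of rank one idempotents $E\in M_n(\mathbb Q)$ whose denominator is at most $M$ and coprime to $Q$, and which satisfy $\|g^{-1}Eg-E_0\|\le1/3$ in Hilbert–Schmidt norm.

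**Lemma 4.2.** *The following hold.*

1. *$|\mathcal E(g)|\ll M^{n+\varepsilon}\mathrm{ht}(g)^{1+\varepsilon}$.*
2. *For $E,E'\in\mathcal E(g)$, the rational number $\mathrm{tr}(EE')$ is positive, with numerator at most $2M^2$.*
3. *Let $E\in\mathcal E(g)$ and $b\mid Q$. The number of $E'\in\mathcal E(g)\setminus\{E\}$ with $E'\equiv E\bmod b$ is $\ll b^{-1}M^{2n+\varepsilon}\mathrm{ht}(g)$.*

*Proof.* Write $g^{-1}Eg=v\xi/(\xi v)$ with $v\in\Lambda$ and $\xi\in\Lambda^*$ primitive. The denominator of $E$ is $|\xi v|$, so $1\le|v||\xi|\le2M$.

(1) If $x/2<|v|\le x$, then $|\xi|\le4M/x$. By Lemma 4.1 there are $O(M^n\mathrm{ht}(g))$ such pairs. We sum over dyadic $x$ between $\lambda_1(\Lambda)$ and $4M/\lambda_1(\Lambda^*)$. There are $O((M\,\mathrm{ht}(g))^\varepsilon)$ of these, because $(\lambda_1(\Lambda)\lambda_1(\Lambda^*))^{-n}\le\mathrm{ht}(g)^2$.

(2) We have $|\mathrm{tr}(EE')-1|\le\frac23+\frac19<1$, and the denominator is at most $M^2$.

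(3) Attach $v',\xi'$ to $E'$. By (2), the integers $\xi v'$ and $\xi'v$ are nonzero. So $|v||\xi'|$ and $|v'||\xi|$ are both at least $1$. Their product is at most $4M^2$, and hence $1\le|v||\xi'|\le4M^2$.

Since $E'\ne E$, by symmetry it suffices to count the $E'$ with $v'$ not parallel to $v$. The congruence gives $v'\in\mathbb Zv+b\Lambda$. Restrict to one of the $O(\log M)$ possible ranges $y/2<|\xi'|\le y$. Then $|v|,|v'|\le x:=8M^2/y$.

Let $\bar\Lambda$ be the orthogonal projection of $\Lambda$ to $v^\perp$. The image of $v'$ is a nonzero point of $b\bar\Lambda$ of length at most $x$. Counting along rays shows that there are at most $\mathcal N_{\bar\Lambda}(x)/b$ such points. Each has at most $3x/|v|$ lifts of length at most $x$. On the other hand, every point of $\bar\Lambda$ of length at most $x$ has at least $x/|v|$ lifts of length at most $2x$.

So there are at most $3\mathcal N_\Lambda(2x)/b$ choices of $v'$, and at most $\mathcal N_{\Lambda^*}(y)$ choices of $\xi'$. Now apply Lemma 4.1. ∎

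## 5. Test vectors

Let $S$ be the set of primes where $\pi$ or $\sigma$ ramifies. Put $r=(n-1)/m$. View $\chi$ as an idele class character, and put $\chi_t=\chi|\cdot|^{it}$.

### Eisenstein series

For $s\in i\mathbb R^r$, let $I(s)$ be the representation of $H(\mathbb A)$ unitarily induced from $\bigotimes_j\tilde\sigma|\det|^{-s_j}$. Its local components are irreducible, unitary and generic. We realize all the $I(s)$ on one inner product space, on which the maximal compact subgroup acts independently of $s$.

Let $u=\otimes u_v$ be a $K$-finite vector. The Eisenstein series $\mathrm{Eis}(u,s)$ is holomorphic on $i\mathbb R^r$. Langlands' spectral decomposition [MW] gives
$$
\Big\|\int\beta(s)\,\mathrm{Eis}(u,s)\,ds\Big\|_{L^2([H])}\ll\|u\|\,\|\beta\|_2\qquad(\beta\in C_c^\infty(i\mathbb R^r)). \tag{2}
$$
By the formula of Casselman–Shalika and Shahidi [Sha], the Whittaker function of $\mathrm{Eis}(u,s)$ is
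$$
c(s)\prod_vW'_{u_v,s},\qquad c(s)=\prod_{i<j}L^S(1-s_i+s_j,\tilde\sigma\times\sigma)^{-1}.
$$
For $v\in S\cup\{\infty\}$, the function $W'_{u_v,s}$ is the Jacquet integral. It is entire in $s$, and for each $s$ it is nonzero for some $u_v$. For $p\notin S$ it is normalized so that the spherical unit vector $u_p^0$ has $W'_{u_p^0,s}(1)=1$.

For $v\in S\cup\{\infty\}$, fix $K$-finite unit vectors $u_v^0$ with $W'_{u^0_v,0}(1)\ne0$. Fix $\varphi\in C_c^\infty(N_{n-1}(\mathbb R)\backslash H(\mathbb R),\psi)$ with $\int\varphi\,\overline{W'_{u^0_\infty,0}}\ne0$. The function $L^S(s,\tilde\sigma\times\sigma)$ has a simple pole at $1$. So on a fixed neighbourhood $\mathcal U$ of $0$ in $i\mathbb R^r$ we have
$$
|W'_{u_p^0,s}(1)|\gg1,\qquad\Big|\int\varphi\,\overline{W'_{u^0_\infty,s}}\Big|\gg1,\qquad|c(s)|\gg\prod_{i<j}|s_i-s_j|. \tag{3}
$$
Also fix Whittaker functions $W_p^0$ of $\pi_p$ with $W^0_p(1)=1$, spherical for $p\notin S$.

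### Howe vectors

Let $K_d(p^k)\subset G_d(\mathbb Z_p)$ be the principal congruence subgroup. Put $J_d=N_d(\mathbb Z_p)K_d(p^k)$, and extend $\psi_k$ to $J_d$ trivially on $K_d(p^k)$. Put $a_d=\mathrm{diag}(p^{-k(d-1)},\dots,p^{-k},1)\in G_{d-1}(\mathbb Q_p)$. Let $V_1=1$ and
$$
V_d=\mathrm{vol}(N_{d-1}\backslash N_{d-1}a_dJ_{d-1})=p^{-k\binom d3}\mathrm{vol}(J_{d-1})\asymp p^{-k\binom{d+1}3}.
$$
The following construction goes back to Howe; compare [HN2, §3].

**Lemma 5.1.** *Suppose a generic irreducible unitary representation of $G_d(\mathbb Q_p)$ has a $K_d(p^k)$-fixed Whittaker function $W^0$ with $W^0(1)\ne0$. Then the Howe vectors in its $K_d(p^k)$-fixed space span a line. For $W$ in that line, $W|_{G_{d-1}}$ is supported on $N_{d-1}a_dJ_{d-1}$, and $\|W\|^2=V_d|W(a_d)|^2$.*

*Proof.* Let $W$ be a Howe vector. The function $f(g)=W(a_dg)$ transforms by $\psi_k$ under $N_d(\mathbb Q_p)$ on the left and under $J_d$ on the right. Suppose $h\in G_{d-1}$ and $f(h)\ne0$. Moving elements of $U_d(\mathbb Z_p)$ from right to left shows that the last row of $h$ is $\equiv(0,\dots,0,1)\bmod p^k$. So $h\in P_{d-1}K_{d-1}(p^k)$, and by induction $h\in N_{d-1}J_{d-1}$. The norm formula and uniqueness now follow from (F1).

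For existence, put $W(g)=\int_{J_d}\overline{\psi_k(x)}W^0(gxa_d^{-1})\,dx$. Write $x=ub$ with $u\in N_d(\mathbb Z_p)$ and $b\in K_d(p^k)$ lower triangular. Then $a_dba_d^{-1}\in K_d(p^k)$, so $W(a_d)=\mathrm{vol}(J_d)W^0(1)\ne0$. ∎

Fix $k_0\ge2$ so large that, for $p\in S$, the vectors $W_p^0$ and $u_p^0$ have level dividing $p^{k_0}$, and (F2) holds for $\pi_p$ and $I(0)_p$ at level $p^{k_0-1}$. Put
$$
Q=\mathrm{lcm}\Big(q,\prod_{p\in S}p^{k_0}\Big).
$$
Let $q_1$ be the product of those $p^k\,\|\,Q$ that divide $q$. Then $q_1\asymp q\asymp Q$.

For $p^k\,\|\,Q$, choose unit Howe vectors $W_p\in\pi_p$ and $u_p\in I(s)_p$ of level $p^k$. The vector $u_p$ can be taken independent of $s$. They generate representations $\tau_p$ of $G(\mathbb Z/p^k)$ and $\rho_p^0$ of $H(\mathbb Z/p^k)$.

*These representations are small.* They are irreducible, because the generator projects to a Howe vector in each irreducible summand, and Howe vectors are unique up to scalars. For $p\notin S$ they embed in $\mathbb C[G_d(R)/B_d(R)]$, with $d=n$ and $d=n-1$ respectively. This gives unipotence and the dimension bound, uniformly in $p$. For $p\in S$ both properties follow from (F2).

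Put $\rho_p=\rho_p^0\otimes(\bar\chi_p\circ\det)$. Then §3 applies to $(\tau_p,\rho_p)$ for every $p\mid q_1$.

For $p\nmid Q$ take $W_p=W_p^0$ and $u_p=u_p^0$. Take $u_\infty=u^0_\infty$, and define $W_\infty$ by $W_\infty|_H=\varphi\cdot(\bar\chi_{t,\infty}\circ\det)$. By (F1), each fixed continuous seminorm of $W_\infty$ is $O((1+|t|)^A)$.

Let $\phi\in\pi$ be the cusp form with Whittaker function $\prod W_v$, let $u=\otimes u_v$, and put
$$
\mathcal Z(s)=\int_{[H]}\phi(h)\,\overline{\mathrm{Eis}(u,s)(h)}\,\chi_t(\det h)\,dh,\qquad \mathcal L(z)=L^Q(\tfrac12+it+z,\pi\times\sigma\otimes\chi).
$$
The superscript means that the Euler factors at $p\mid Q$ are removed.

**Lemma 5.2.** *For $s\in\mathcal U$,*
$$
|\mathcal Z(s)|^2\gg q^{-\binom n2-\varepsilon}\prod_{i<j}|s_i-s_j|^2\prod_j|\mathcal L(s_j)|^2 .
$$

*Proof.* Rankin–Selberg unfolding and analytic continuation give
$$
\mathcal Z(s)=\overline{c(s)}\prod_j\mathcal L(s_j)\prod_{v\mid Q\infty}\int_{N_{n-1}\backslash H(\mathbb Q_v)}W_v\,\overline{W'_{u_v,s}}\;\chi_{t,v}(\det).
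$$
All the displayed local integrands have compact support. The archimedean factor is $\gg1$ in absolute value, by (3).

At $p^k\,\|\,Q$ the integrand is constant on its support $N_{n-1}a_nJ_{n-1}$, since $\chi_p\circ\det$ is trivial on $J_{n-1}$. As $a_n=p^{-k}a_{n-1}$ in $H$, the integral has absolute value
$$
V_n\,|W_p(a_n)|\,|W'_{u_p,s}(a_{n-1})|=(V_n/V_{n-1})^{1/2}\,\|W'_{u_p,s}\| .
$$
Invariant Hilbert norms on $I(s)_p$ are proportional, so $\|W'_{u_p,s}\|=\|W'_{u^0_p,s}\|$. This is $\gg1$ by (3). Finally $V_n/V_{n-1}\asymp p^{-k\binom n2}$, and the product of the constants over $p\mid Q$ is $\gg q^{-\varepsilon}$. ∎

## 6. The weight and the amplifier

**Lemma 6.1.** *For fixed $D$ in the enveloping algebra of $G(\mathbb R)$,*
$$
\int_{[\bar G]}|D\phi|^2\,\mathrm{ht}^{1+\varepsilon}\ll(1+|t|)^AQ^{n^2\varepsilon}.
$$

*Proof.* Replacing $W_\infty$ by $DW_\infty$, we may drop $D$ from the notation. Let $e_n=(0,\dots,0,1)$ and $\Delta(g)=|\det g|/\|e_ng\|^n$, with the adelic norm. Then
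$$
\big(\mathrm{covol}\,\Lambda^*/\lambda_1(\Lambda^*)^n\big)^{1+\varepsilon}\le\sum_{\gamma\in P_n(\mathbb Q)\backslash\bar G(\mathbb Q)}\Delta(\gamma g)^{1+\varepsilon}.
$$
By Rankin–Selberg unfolding [JS], the integral of the right side against $|\phi|^2$ is a constant times
$$
\prod_v\int_{K_v}\int_{N_{n-1}\backslash H(\mathbb Q_v)}|W_v(hx)|^2|\det h|^{\varepsilon}\,dh\,dx,
$$
where $K_v$ is the standard maximal compact subgroup.

The primes $p\nmid Q$ contribute at most $L^S(1+\varepsilon,\pi\times\tilde\pi)\ll1$. The archimedean factor converges for every smooth vector [JS]. It is therefore the square of a continuous seminorm, by the Banach–Steinhaus theorem.

Let $p^k\,\|\,Q$, and let $h$ have Iwasawa diagonal part $(y_1,\dots,y_{n-1})$. Put $y_n=1$. Invariance under $K_n(p^k)$ forces $|y_i/y_{i+1}|\le p^k$ whenever $W_p(hx)\ne0$. So $|\det h|\le p^{kn^2}$ on the support. By (F1), the factor at $p$ is at most $p^{kn^2\varepsilon}\|W_p\|^2$.

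For the other term in $\mathrm{ht}$, apply the same argument to $\phi({}^tg^{-1})$. Its local Whittaker functions are $\widetilde W_v(g)=W_v(w_0{}^tg^{-1})$, with $w_0$ the long Weyl element. By (F1), the ratio $\|\widetilde W_p\|/\|W_p\|$ depends only on $\pi_p$. It equals $1$ for $p\notin S$, because then $\widetilde{W}{}^0_p=\overline{W_p^0}$. ∎

From now on put
$$
M=q^{1/(2n)}\ \text{ if $q$ is prime},\qquad M=q^{1/(18n)}\ \text{ otherwise}. \tag{4}
$$
Let $\omega$ be the central character of $\pi$. We identify a test function $f$ on $G$ with its central average $g\mapsto\int f(zg)\omega(z)\,dz$. This is compatible with convolution and with $f^*(g)=\overline{f(g^{-1})}$. The notation $f|_H$ always means the restriction of this average.

**Lemma 6.2.** *There is a spherical Hecke operator $\mathcal A$ at primes not dividing $Q$ with the following properties.*

1. *It is a combination of double cosets of integer matrices with determinant at most $M$.*
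2. *It acts on $\phi$ by a scalar $\Sigma\gg M/\log M$.*
3. *For all $s\in i\mathbb R^r$, the spherical eigenvalue of $(\mathcal A*\mathcal A^*)|_H$ on $I(s)\otimes\bar\chi_t$ is $O(\Sigma M^{2\theta}\log M)$.*

*Proof.* Take $x=M$ in (F4). Each term of the sum is $O(M^{1-2/(n^2+1)}\log M)$. Hence the terms with $j>n^2+1$ or $\ell\mid Q$ contribute $o(M)$.

By (F3), $\sum_i\alpha_{\ell,i}^j$ is a combination, with bounded coefficients, of the eigenvalues $\lambda(\ell,\mu)$ of the $T(\ell,\mu)$, where $\mu$ runs over partitions of $j$. So there are $j\le n^2+1$ and a partition $\mu$ of $j$ with
$$
\Sigma:=\sum_{\ell^j\le M,\ \ell\nmid Q}|\lambda(\ell,\mu)|^2\gg M/\log M .
$$
The $n$ entries of $\mu$ are not all equal, since otherwise $j\ge2$ and $|\lambda(\ell,\mu)|=1$. Put $\mathcal A=\sum_\ell\overline{\lambda(\ell,\mu)}\,T(\ell,\mu)$, summed over the same primes. Then (1) and (2) hold.

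For (3) we follow [Ma, §4]. Let $\mu'$ be any bounded dominant weight. By the Cartan decomposition, $T(\ell,\mu')|_H$ is a sum of at most $n$ unimodular multiples of $\ell^{\|\nu\|-\|\mu'\|}T(\ell,\nu)$. Here $\nu=(\mu'_{i'}-\mu'_i)_{i'\ne i}\in\mathbb Z^{n-1}$ for some $i$.

We have $\|\mu'\|-\|\nu\|=\frac12|\nu|_1$, where $|\cdot|_1$ is the $\ell^1$-norm. By (F3), the eigenvalue of $T(\ell,\nu)$ is $O(\ell^{\theta|\nu|_1})$. So the eigenvalue of $T(\ell,\mu')|_H$ is $O(1)$, and it is $O(\ell^{\theta-1/2})$ unless all entries of $\mu'$ are equal.

By (F3) again, $T(\ell,\mu)*T(\ell,\mu)^*$ is a bounded combination of operators $T(\ell,\mu')$ with $\mu'$ bounded. The eigenvalue in (3) is therefore
$$
\ll\Sigma+\Big(\sum_\ell|\lambda(\ell,\mu)|\,\ell^{\theta-1/2}\Big)^2\ll\Sigma M^{2\theta}\log M.\qquad∎
$$

## 7. The period bound

**Proposition 7.1.** $\displaystyle\int_{\mathcal U}|\mathcal Z(s)|^2\,ds\ll(1+|t|)^Aq^\varepsilon M^{-1+2\theta}$.

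*Proof.* Let $\beta\in C_c^\infty(\mathcal U)$ with $\|\beta\|_2=1$, and put
$$
\Psi=(\bar\chi_t\circ\det)\int\beta(s)\,\mathrm{Eis}(u,s)\,ds .
$$
The form $\phi$ decays rapidly on $[H]$, so $\int_{[H]}\phi\bar\Psi=\int\bar\beta\mathcal Z$. By duality it suffices to bound the square of this period by the stated quantity. We write $\mathsf R$ for right convolution.

**Step 1: the test function.** A parametrix for a high power of an elliptic operator gives
$$
\phi=\mathsf R(f_1)D\phi+\mathsf R(f_2)\phi .
$$
Here $D$ is a fixed element of the enveloping algebra, and $f_1,f_2\in C_c(G(\mathbb R))$ are fixed functions supported where $\|g^{-1}E_0g-E_0\|\le1/3$. So it suffices to bound
$$
\mathcal P=\int_{[H]}\mathsf R(f)\phi'\cdot\bar\Psi\qquad\text{for }(f,\phi')=(f_1,D\phi)\text{ and }(f_2,\phi).
$$

Let $K_Q=\prod_{p\mid Q}G(\mathbb Z_p)$. Put $\tau=\bigotimes\tau_p$, $\rho=\bigotimes\rho_p$ and $v_0=\bigotimes W_p$, with products over $p\mid Q$. For $x\in K_Q$ put
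$$
F_Q(x)=\dim\tau\cdot\overline{\langle xv_0,v_0\rangle},
$$
and extend by zero. By Schur orthogonality, $F_Q$ is a self-adjoint idempotent that fixes $v_0$. By Lemma 3.1, $F_Q|_H$ is supported on the product of the groups $J_{n-1}$. Hence
$$
\big\|F_Q|_H\big\|_{L^1}=\prod_{p\mid Q}\dim\tau_p\cdot\mathrm{vol}(J_{n-1})\ll q^\varepsilon. \tag{5}
$$

Let $F$ be the central average of $f\otimes F_Q\otimes\mathcal A$. Define
$$
\Theta_0(g)=\int_{H(\mathbb A)}\Psi(h)\overline{F(h^{-1}g)}\,dh,\qquad\Theta(g)=\sum_{\gamma\in H(\mathbb Q)\backslash\bar G(\mathbb Q)}\Theta_0(\gamma g).
$$
Unfolding gives $\Sigma\mathcal P=\int_{[H]}\mathsf R(F)\phi'\cdot\bar\Psi=\int_{[\bar G]}\phi'\bar\Theta$. The rapid decay of $\phi'$ ensures absolute convergence. Cauchy–Schwarz and Lemma 6.1 now give
$$
\Sigma^2|\mathcal P|^2\ll(1+|t|)^Aq^\varepsilon\int_{[\bar G]}|\Theta|^2\,\mathrm{ht}^{-1-\varepsilon}. \tag{6}
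$$

**Step 2: the norm of $\Theta_0$.** The same unfolding gives
$$
\int_{H(\mathbb Q)\backslash\bar G(\mathbb A)}|\Theta_0|^2=\big\langle\mathsf R\big((F*F^*)|_H\big)\Psi,\Psi\big\rangle_{L^2([H])}.
$$
The Hecke part of this operator multiplies $\beta(s)$ by the eigenvalue in Lemma 6.2(3). The parts at $\infty$ and at $Q$ are bounded by their $L^1$-norms. By (2) and (5),
$$
\int_{H(\mathbb Q)\backslash\bar G(\mathbb A)}|\Theta_0|^2\ll q^\varepsilon\,\Sigma M^{2\theta}. \tag{7}
$$

**Step 3: the terms of $\Theta$ are almost orthogonal.** We claim that, for all $g\in G(\mathbb A)$,
$$
\int_{K_Q}|\Theta(gx)|^2dx\ll q^\varepsilon\,\mathrm{ht}(g)^{1+\varepsilon}\sum_\gamma\int_{K_Q}|\Theta_0(\gamma gx)|^2dx. \tag{8}
$$
Both sides are invariant under $G(\mathbb Q)$ on the left and $K_Q$ on the right. So we may assume $g\in G(\mathbb R)\prod_{p\nmid Q}G(\mathbb Z_p)$.

The cosets $\gamma$ correspond bijectively to the rational rank one idempotents $E=\gamma^{-1}E_0\gamma$. Suppose $\Theta_0(\gamma gx)\ne0$ for some $x\in K_Q$. Then $(gx)^{-1}E(gx)=y^{-1}E_0y$ for some $y$ in the support of $F$. The support conditions on $f$, $F_Q$ and $\mathcal A$ show that $E\in\mathcal E(g_\infty)$.

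At the places dividing $Q$ we can then write $\gamma=zh_\gamma x_\gamma$, with $z$ central, $h_\gamma\in H$ and $x_\gamma\in K_Q$. In the integral defining $\Theta_0(\gamma gx)$, the integration over these places gives a constant multiple of
$$
\Big\langle xv_0,\ x_\gamma^{-1}\int_{H\cap K_Q}\overline{\Psi(hh_\gamma h')}\;h'v_0\,dh'\Big\rangle,
$$
where $h$ is the variable at the other places. The function $h'\mapsto\Psi(hh_\gamma h')$ is a matrix coefficient of $\rho$, so the inner integral lies in $\tau[\rho]$. Integrating over $h$, we find
$$
\Theta_0(\gamma gx)=\langle xv_0,y_E\rangle\quad(x\in K_Q)\qquad\text{for some }y_E\in x_\gamma^{-1}\tau[\rho]=\tau_E .
$$
Here $\tau_E$ and its projection $\Pi_E$ are defined as in §3. They are tensor products over $p\mid Q$.

By Schur orthogonality, (8) says that $\|\sum y_E\|^2\ll q^\varepsilon\mathrm{ht}(g)^{1+\varepsilon}\sum\|y_E\|^2$. Since $2|\langle y_E,y_{E'}\rangle|\le\|\Pi_E\Pi_{E'}\|(\|y_E\|^2+\|y_{E'}\|^2)$, it is enough to prove, for each $E\in\mathcal E(g_\infty)$, that
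$$
\sum_{E'\in\mathcal E(g_\infty)\setminus\{E\}}\|\Pi_E\Pi_{E'}\|\ll q^\varepsilon\,\mathrm{ht}(g)^{1+\varepsilon}. \tag{9}
$$
We use Proposition 3.3 at the primes dividing $q_1$, and the trivial bound at the other primes dividing $Q$.

Suppose $q$ is prime. Then $q_1=q$ and $2M^2<q$. By Lemma 4.2(2), $\mathrm{tr}(EE')\not\equiv0\bmod q$. So a term of (9) is $O(q^{-1/2})$ unless $E'\equiv E\bmod q$. By Lemma 4.2, the sum is
$$
\ll q^\varepsilon\,\mathrm{ht}(g)^{1+\varepsilon}\big(M^nq^{-1/2}+M^{2n}q^{-1}\big).
$$

For general $q$, the product of the local factors $b_0$ is at most $2M^2$, by Lemma 4.2(2). Sort the $E'$ by the product $b$ of the local factors $b_1$. By Lemma 4.2, the sum is
$$
\ll q^{\varepsilon-1/12}\,\mathrm{ht}(g)^{1+\varepsilon}M^{1/2}\sum_{b\mid q_1}b^{1/4}\min\Big(M^n,\frac{M^{2n}}b\Big)\ll q^{\varepsilon-1/12}\,\mathrm{ht}(g)^{1+\varepsilon}M^{\frac12+\frac{5n}4}.
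$$
We have $\frac12+\frac{5n}4\le\frac{3n}2$. In both cases, the choice (4) gives (9), and hence (8).

**Step 4: conclusion.** Divide (8) by $\mathrm{ht}(g)^{1+\varepsilon}$, integrate over $[\bar G]$, and unfold. The integral in (6) is then $O(q^\varepsilon)$ times the integral in (7). Therefore
$$
|\mathcal P|^2\ll(1+|t|)^Aq^\varepsilon M^{2\theta}/\Sigma\ll(1+|t|)^Aq^\varepsilon M^{-1+2\theta}.\qquad∎
$$

## 8. Proof of Theorem 2

Put $\Phi(s)=\prod_j\mathcal L(s_j)$. Lemma 5.2 and Proposition 7.1 give
$$
\int_{\mathcal U}|\Phi(s)|^2\prod_{i<j}|s_i-s_j|^2\,ds\ll(1+|t|)^Aq^{\binom n2+\varepsilon}M^{-1+2\theta}. \tag{10}
$$

Since $m<n$, the function $\mathcal L$ is entire. By the convexity bound it is $\ll(q(1+|t|))^{O(1)}$ for $|z|\le1$. So on the box $\mathcal B=\{s\in i\mathbb R^r:|s_j|\le q^{-\varepsilon}\}$, the function $\Phi$ differs by $O((1+|t|)^A)$ from a Taylor polynomial $P$ of degree $O_\varepsilon(1)$.

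All norms on polynomials of bounded degree are equivalent. Rescaling the box therefore gives
$$
|P(0)|^2\ll q^{r^2\varepsilon}\int_{\mathcal B}|P(s)|^2\prod_{i<j}|s_i-s_j|^2\,ds .
$$
Hence $|\mathcal L(0)|^{2r}=|P(0)|^2$ also satisfies the bound in (10). Now $2r=2(n-1)/m$, and $M=q^{2(n-1)\delta}$ by (4). We obtain
$$
L^Q(\tfrac12+it,\pi\times\sigma\otimes\chi)\ll(1+|t|)^Aq^{\,nm/4-m(1-2\theta)\delta+\varepsilon}. \tag{11}
$$

It remains to restore the Euler factors at $Q$. Those at $p\notin S$ equal $1$. For $p\in S$, the inverse Euler factor is a product of at most $nm$ terms $1-\alpha p^{-s}$.

By the Phragmén–Lindelöf principle, (11) persists for $|\mathrm{Re}\,s-\frac12|\le1/\log q$. Choose a circle about $\frac12+it$, of radius at most $1/\log q$, at distance $\gg1/\log q$ from the zeros of these boundedly many terms. On this circle the missing Euler factors are $(\log q)^{O(1)}$. The maximum principle, applied to the entire function $L(s,\pi\times\sigma\otimes\chi)$, proves Theorem 2, and with it Theorem 1. ∎
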